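\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\dv}{div}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}

\title{The sharp genus bound for curves with\\ infinitely many points of degree $d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a curve over a number field, and let $d$ be the least degree in which $X$ has infinitely many points. We prove that either infinitely many of these points are pulled back from another curve, or $X$ is a Debarre--Fahlaoui curve, or $X$ has genus at most $\lfloor d^2/4\rfloor+1$. The bound is attained for every $d\ge10$. The best previous bound, due to Kadets and Vogt, is asymptotic to $3d^2/4$. As a consequence we obtain the geometric classification of curves with infinitely many sextic points, which was the first open case of the classification problem.
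\end{abstract}

\section{Introduction}

Curves are smooth, projective and geometrically integral. Let $X$ be a curve of genus $g$ over a number field $k$. Its \emph{minimum density degree} $\delta(X/k)$ is the least $d$ such that $X$ has infinitely many closed points of degree $d$. Let $\bar\delta(X)$ be the minimum of $\delta(X/k')$ over all finite extensions $k'/k$. By Faltings' theorem, $\bar\delta(X)=1$ exactly when $g\le1$. The problem is to describe the curves with any other given value of $\delta$ or $\bar\delta$.

\subsection{Previous results}

There are two standard sources of points of degree $d$ on curves of large genus. The first is pullback along a morphism $X\to Y$. The second was found by Debarre and Fahlaoui \cite{DF}. Let $E$ be an elliptic curve, and for $e\in E$ let $H_e\subset\Sym^2E$ be the curve of divisors containing $e$. A \emph{DF map of degree $d$} is a morphism $\iota:X\to\Sym^2E$, birational onto its image, with $\deg\iota^*H_e=d$. If $E(k)$ is infinite, the divisors $\iota^*H_e$ give infinitely many points of degree at most $d$.

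Let $H$ be the numerical class of $H_e$, and $F$ the class of a fibre of the sum map $\Sym^2E\to E$. Then $H^2=H\cdot F=1$, $F^2=0$, and the canonical class is $F-2H$. Put $n=\iota(X)\cdot F$. Then $\iota(X)\equiv nH-(n-d)F$, and adjunction gives
\begin{equation}\label{eq:DF}
2g-2\le(2d-n)(n-1)\le d(d-1).
\end{equation}
Following \cite{KV}, we call $X$ a \emph{Debarre--Fahlaoui curve of type $d$} if it has such a map with $d<n\le2d$.

Harris and Silverman \cite{HS} for $d=2$, and Abramovich and Harris \cite{AH} for $d=3$, showed that a curve with $\bar\delta=d$ is geometrically a degree $d$ cover of $\PP^1$ or of an elliptic curve. Abramovich and Harris also asserted a general genus bound, but its proof has a gap; see \cite[\S1.1]{KV}.

The best general result is due to Kadets and Vogt \cite[Theorems 1.3 and 1.4]{KV}. They prove Theorem~\ref{thm:main} below with (3) replaced by
\begin{equation}\label{eq:KV}
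g\le\max\Big\{\frac{(d-1)(d-2)}2+2,\ 3m(m-1)+m(3d-1-6m)\Big\},\qquad m=\lceil d/2\rceil-1.
\end{equation}
They also classify the curves with $\bar\delta=4$ and $5$, and name curves of genus $11$ with $\bar\delta=6$ as the next open case. Van Schaick \cite{vS} has recently extended the classification for $d\le5$ to function fields.

\subsection{New results}

\begin{theorem}\label{thm:main}
Let $X$ be a curve of genus $g$ over a number field $k$, with $\delta(X/k)=d\ge2$. Then at least one of the following holds.
\begin{enumerate}
\item[(1)] There is a $k$-morphism $f:X\to Y$ of degree at least $2$ with $d=\delta(Y/k)\deg f$.
\item[(2)] $X$ is a Debarre--Fahlaoui curve of type $d$ over $k$, with $E(k)$ infinite.
\item[(3)] $g\le\lfloor d^2/4\rfloor+1$.
\end{enumerate}
In particular, if \textup{(1)} fails then $g\le d(d-1)/2+1$.
\end{theorem}

The number $d(d-1)/2+1$ is the genus of the curves constructed on $\Sym^2E$ in \cite{DF}. It is smaller than \eqref{eq:KV} for all $d\ge7$. The bound in (3) compares with \eqref{eq:KV} as follows.
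\[
\begin{array}{c|cccccc}
d&6&7&8&10&20&d\to\infty\\\hline
\text{Kadets--Vogt}&16&24&33&56&261&\sim3d^2/4\\
\text{Theorem \ref{thm:main}}&10&13&17&26&101&\sim d^2/4
\end{array}
\]

\begin{theorem}\label{thm:sharp}
For every $d\ge10$ there is a curve $X$ of genus $\lfloor d^2/4\rfloor+1$ over a number field $k$, with $\delta(X/k)=\bar\delta(X)=d$, such that \textup{(1)} and \textup{(2)} fail over every finite extension of $k$.
\end{theorem}

For even $d\ge8$, curves of this genus on abelian surfaces already appear in \cite[Proposition 5.15]{DF}. We use bielliptic surfaces, which handle both parities.

\begin{corollary}\label{cor:six}
If $\bar\delta(X)=6$, then $X_{\bar k}$ is a degree $6$ cover of $\PP^1$ or of an elliptic curve, or a Debarre--Fahlaoui curve of type $6$. The same statement holds with $7$ in place of $6$, except possibly when $g=13$.
\end{corollary}

We do not settle the case $(d,g)=(7,13)$.

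Theorem~\ref{thm:main} follows from a description of almost all points of degree $d$, in which $d$ need not be minimal.

\begin{theorem}\label{thm:points}
Let $X$ be a curve of genus $g>d^2/4+1$ over a number field $k$. All but finitely many closed points $P$ of degree $d$ are of one of the following kinds:
\begin{enumerate}
\item[(i)] $P$ is a fibre of a $k$-morphism $X\to\PP^1$ of degree $d$;
\item[(ii)] $P=f^*Q$, where $f:X\to Y$ is one of finitely many $k$-morphisms of degree at least $2$ to curves of positive genus, and $Q$ is a closed point of $Y$;
\item[(iii)] $P=\iota^*H_e$, where $\iota:X\to\Sym^2E$ is one of finitely many DF maps of degree $d$ over $k$, and $e\in E(k)$.
\end{enumerate}
If $g>d(d-1)/2+1$, then \textup{(iii)} does not occur.
\end{theorem}

\subsection{The method}

The argument resembles that of Levin \cite{Le}, who estimates from both sides the discriminant of the order generated by an algebraic point. Vojta's inequality \cite{Vo} bounds it below in terms of the genus. A subadditivity inequality for two subrings of the residue field bounds it above.

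Our argument can be phrased in terms of a different order. Let $P$ and $D$ be general members of a family of degree $d$ points parametrized by an abelian variety. The values at $P$ of the functions in $H^0(X,jD)$ form a subspace $W_j$ of the residue field $k(P)$, and $\bigoplus_{j\ge0}W_jt^j$ is a $k[t]$-order in $k(P)[t]$. By formula \eqref{eq:genus} below, its discriminant is $t^{2(g+d-2)}$. This identity is analogous to Vojta's inequality. Levin's two subrings come from two given projections of the curve. Our curve has no given projections, and we use two translates of one subspace under the abelian variety. The subadditive quantity is then the rate at which a subspace grows under multiplication, and this rate controls the discriminant.

Studying the growth of $|jD|$ goes back to \cite{AH,DF,KV}. Pareschi and Popa \cite{PP} prove a related Castelnuovo bound for curves in principally polarized abelian varieties. Our use of intersections of translates is borrowed from Hamidoune's isoperimetric method \cite{Ha} and its linear version by Bachoc, Serra and Z\'emor \cite{BSZ}. The main new step is an inverse theorem: if a single step $W_j\to W_{j+1}$ with $j\ge 1$ gains only one dimension without filling the residue field, and the family is not a pullback, then it comes from a DF map.

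\section{Abelian families of points}\label{sec:families}

In Sections \ref{sec:families}--\ref{sec:lines}, $k\subset\C$ is a finitely generated field and $X/k$ is a curve of genus $g\ge2$. Let $A\subset\Pic^d_X$ be a translate, by a $k$-point, of a nonzero abelian subvariety $B\subset\Pic^0_X$ defined over $k$. Suppose that a general member of $A$ has $h^0=1$. There is then a dense open $A^\circ\subset A$ and a $k$-morphism $A^\circ\to\Sym^dX$, $a\mapsto D_a$, where $D_a$ is the unique effective divisor in the class $a$. We call $A$ an \emph{abelian family of points} if, in addition, the generic divisor is a single closed point of degree $d$ on $X_{k(A)}$.

\begin{theorem}\label{thm:geom}
For an abelian family of points, at least one of the following holds.
\begin{enumerate}
\item[(a)] There is a $k$-morphism $f:X\to Y$ of degree at least $2$, with $g(Y)\ge1$, such that each $D_a$ is the pullback of an effective divisor on $Y$ defined over $k(a)$.
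\item[(b)] $\dim A=1$, and there is a DF map $\iota:X\to\Sym^2A$ over $k$ with $D_a=\iota^*H_a$ for all $a\in A^\circ$.
\item[(c)] $g\le\lfloor d^2/4\rfloor+1$.
\end{enumerate}
\end{theorem}

Let $I\subset X\times A$ be the closure of the universal divisor over $A^\circ$. It is a prime divisor over $k$. It dominates $A$, and it dominates $X$ because $D_a$ is not constant. Its geometric components are conjugate, so each of them dominates both factors. Hence the fibres
\[
I_x=I|_{\{x\}\times A}\qquad(x\in X)
\]
form a nonconstant family of effective divisors on $A$.

Let $Y$ be the normalization of the image of the $k$-morphism $x\mapsto I_x$ from $X$ to the Hilbert scheme of $A$, and let $f:X\to Y$ be the induced map. Then $I$ is the pullback of a divisor on $Y\times A$, so each $D_a$ is a pullback from $Y$. The $D_a$ are not all linearly equivalent, so $g(Y)\ge1$. Thus (a) holds if $\deg f\ge2$.

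\medskip
\emph{Until the end of Section \ref{sec:lines}, assume that $x\mapsto I_x$ is birational onto its image.}
\medskip

Fix a point $a\in A(\C)$ that is generic over $k$, and write $P=D_a=p_1+\dots+p_d$. The $p_i$ are distinct, and $\Aut(\C/k(a))$ permutes them transitively. Each $(p_i,a)$ is a $k$-generic point of $I$, so each $p_i$ is a $k$-generic point of $X$.

\begin{lemma}\label{lem:generic}
Let $p$ be one of the $p_i$.
\begin{enumerate}
\item[(i)] The divisors $I_{p_1},\dots,I_{p_d}$ are pairwise distinct and algebraically equivalent.
\item[(ii)] $I_p$ is reduced, and $\Aut(\C/k(p))$ permutes its components transitively.
\item[(iii)] Some two points of $I_p$ differ by a non-torsion element of $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The map $x\mapsto I_x$ is injective outside a finite set of $\bar k$-points, and $X$ is connected.

(ii) $I_p$ is a geometric generic fibre of $I\to X$, the scheme $I$ is integral, and the characteristic is zero.

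(iii) Otherwise $I_p$ is countable. Then $\dim A=1$, and $I_p$ is the translate by $a$ of a divisor $Z$ of torsion points of $B$. The translates of $Z$ by points of $A$ form a curve in the Hilbert scheme, defined over $\bar k$ and dominated by $A$. This curve contains the image of the generic point $p$, so it is the image of $X$. Hence $A$ dominates $X$, contradicting $g\ge2$.
\end{proof}

\section{The genus formula and subadditivity}\label{sec:sub}

We now work over $\C$, and identify $B$ with $A$ by $\beta\mapsto a+\beta$. For a divisor $Z$ on $B$ and $c\in B$, let $Z^c$ be the pullback of $Z$ under $\beta\mapsto c-\beta$. Given divisors $Z$ and $Z'$, the divisors $Z^c$ and $Z'$ have no common component for general $c$.

\subsection{The spaces $W_j$}

Let $\cP$ be the Poincar\'e bundle on $X\times B$, trivialized along $\{q\}\times B$ for some $q\in X$. The trivialization determines isomorphisms $\cP_\beta\otimes\cP_\gamma\cong\cP_{\beta+\gamma}$ which are commutative, associative and algebraic in $(\beta,\gamma)$. Put
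\[
R_i=\cP|_{\{p_i\}\times B}\in\Pic^0(B),\qquad R=R_1\oplus\dots\oplus R_d.
\]
The fibres of $R$ have a coordinatewise multiplication $R(\beta)\times R(\gamma)\to R(\beta+\gamma)$. The vectors all of whose coordinates are nonzero form a commutative group $G$, with an exact sequence
\[
1\to(\C^\times)^d\to G\to B\to0.
\]

We also write $R$ and $R_i$ for the $\C(B)$-vector spaces of rational sections of these bundles. A \emph{subspace} will mean a $\C(B)$-subspace of $R$, or equivalently a subbundle over some dense open subset of $B$. An element $r\in G$ lying over $\beta$ acts on $R$ by $(ru)(c)=r\cdot u(c-\beta)$. This action is semilinear. It therefore preserves dimensions, sums and intersections of subspaces. It also preserves each $R_i$.

Let $M=\cO_X(P)$, and trivialize $M$ at each $p_i$. For $j\ge1$, restriction to $P$ gives a map $\mathrm{pr}_{B*}(M^j\otimes\cP)\to R$. Let $W_j$ be its image at the generic point of $B$, and let $w_j=\dim W_j$. For general $\beta$, the fibre $W_j(\beta)$ is the image of $H^0(X,M^j\otimes\cP_\beta)$ in $R(\beta)$.

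Let $\ell_j$ be the generic value of $h^0(M^j\otimes\cP_\beta)$. Then $\ell_0=0$, $\ell_1=1$, and $\ell_j=jd-g+1$ for large $j$. Since $M=\cO_X(P)$, we have $w_j=\ell_j-\ell_{j-1}$. Therefore
\begin{equation}\label{eq:genus}
w_1=1,\qquad g-1=\sum_{j\ge1}(d-w_j).
\end{equation}

\begin{lemma}\label{lem:nocoord}
If $W_j\ne R$, then $W_j$ contains none of the $R_i$.
\end{lemma}

\begin{proof}
We have $R_i\subset W_j$ exactly when $h^0(L(-P+p_i))>h^0(L(-P))$ for general $L$ in the $j$-fold sum $A+\dots+A\subset\Pic^{jd}_X$. This sum is defined over $k$, and $\Aut(\C/k(a))$ permutes the $p_i$ transitively. So the condition holds for all $i$ or for none.
\end{proof}

By the seesaw principle, $\cO(I)\cong M\otimes\cP\otimes\mathrm{pr}_B^*T$ for some line bundle $T$ on $B$. The section defining $I$ restricts to sections
\[
\theta_i\in H^0(B,R_i\otimes T),\qquad\dv\theta_i=I_{p_i}.
\]
Let $\Sigma\subset G$ be the set of vectors $(\theta_1(\beta),\dots,\theta_d(\beta))$, where $\beta\notin\bigcup_iI_{p_i}$ and the line $T(\beta)$ is trivialized in any way. For a subspace $U$, put
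\[
\Sigma U=\sum_{s\in\Sigma}sU,\qquad\partial U=\dim\Sigma U-\dim U\ge0.
\]
We call $\partial U$ the \emph{defect} of $U$. Every element of $\Sigma$ is the restriction to $P$ of a section of some $M\otimes\cP_\beta$. Hence
\begin{equation}\label{eq:mult}
\Sigma W_j\subset W_{j+1}.
\end{equation}

\subsection{Subspaces of small defect}

\begin{lemma}[Subadditivity]\label{lem:sub}
For $r\in G$ we have $\Sigma(rU)=r\Sigma U$, and so $\partial(rU)=\partial U$. For any subspaces $U_1,U_2$,
\[
\partial(U_1+U_2)+\partial(U_1\cap U_2)\le\partial U_1+\partial U_2.
\]
Equality holds if and only if $\Sigma(U_1\cap U_2)=\Sigma U_1\cap\Sigma U_2$.
\end{lemma}

\begin{proof}
The first claim holds because $G$ is commutative. For the rest, take dimensions in $\Sigma(U_1+U_2)=\Sigma U_1+\Sigma U_2$ and $\Sigma(U_1\cap U_2)\subset\Sigma U_1\cap\Sigma U_2$.
\end{proof}

\begin{lemma}\label{lem:zero}
If $\partial U=0$, then $U$ is a sum of some of the $R_i$.
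\end{lemma}

\begin{proof}
We have $sU=\Sigma U$ for every $s\in\Sigma$. So $s_1s_2s_3^{-1}s_4^{-1}$ stabilizes $U$ for all $s_1,\dots,s_4\in\Sigma$. Let $\Lambda$ be the stabilizer of $U$ in $(\C^\times)^d$. It suffices to show that $\Lambda$ acts on the $R_i$ by pairwise distinct characters.

Suppose that the characters on $R_i$ and $R_j$ agree, with $i\ne j$. Let $\rho=\theta_i/\theta_j$. Its divisor $Z=I_{p_i}-I_{p_j}$ is nonzero by Lemma~\ref{lem:generic}(i). Fix $c\in B$. For general $\beta,\beta'$, choose $s_1,s_2,s_3,s_4$ over $\beta$, $c-\beta$, $\beta'$, $c-\beta'$. Then $s_1s_2s_3^{-1}s_4^{-1}\in\Lambda$, so
\[
\rho(\beta)\rho(c-\beta)=\rho(\beta')\rho(c-\beta')\quad\text{in the line }R_i(c)\otimes R_j(c)^{-1}.
\]
Thus the rational function $\beta\mapsto\rho(\beta)\rho(c-\beta)$ is constant. But its divisor $Z+Z^c$ is nonzero for general $c$, a contradiction.
\end{proof}

Say that $U$ has \emph{full support} if its projection to every $R_i$ is nonzero. This holds for $U$ if and only if it holds for $\Sigma U$. Call $U$ \emph{admissible} if it has full support and $\Sigma U$ contains none of the $R_i$.

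\begin{lemma}\label{lem:descent}
If there is an admissible subspace of defect at most $1$, then there is an admissible subspace of dimension $1$ and defect $1$.
\end{lemma}

\begin{proof}
Let $U$ be admissible with $\partial U\le1$, and put $V=\Sigma U$. By Lemma~\ref{lem:zero}, every nonzero subspace of $V$ has positive defect. Applying this to $sU$ with $s\in\Sigma$ gives $\partial U=1$. Note also that $U$ contains no $R_i$.

Suppose that $\dim U\ge2$. The subspaces $sU$, for $s\in\Sigma$, are hyperplanes in $V$ and span $V$. Choose $s,t\in\Sigma$ with $sU\ne tU$. Then $sU+tU=V$, and $U'=sU\cap tU$ has dimension $\dim U-1>0$. By Lemma~\ref{lem:sub},
\[
2\le\partial V+\partial U'\le\partial(sU)+\partial(tU)=2.
\]
Hence $\partial U'=1$ and $\Sigma U'=sV\cap tV$. This space contains $stU$ and has dimension $\dim U$, so $\Sigma U'=stU$. Therefore $U'$ is admissible, and we conclude by induction on the dimension.
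\end{proof}

\section{Lines of defect one}\label{sec:lines}

\begin{proposition}\label{prop:line}
If there is an admissible subspace of dimension $1$ and defect $1$, then conclusion \textup{(b)} of Theorem~\ref{thm:geom} holds.
\end{proposition}

\begin{proof}
Let $U$ be such a subspace, spanned by $(v_1,\dots,v_d)$. Each $v_i$ is a nonzero rational section of $R_i$. The space $V=\Sigma U$ has dimension $2$ and contains no $R_i$, so $d\ge3$. Write
\[
I_{p_i}=\Theta_0+\Theta_i,\qquad\dv v_i=N_0+N_i\qquad(1\le i\le d),
\]
where $\Theta_0$ and $N_0$ are the coefficientwise minima of the divisors on the left. Then $\Theta_1,\dots,\Theta_d$ are effective, with no component common to all of them. The same holds for $N_1,\dots,N_d$. Below, the indices $i,j,l$ lie in $\{1,\dots,d\}$.

\medskip\noindent
\emph{Step 1. For every $c\in B$, the divisors $\Phi_i(c)=\Theta_i+N_i^c$ lie in a linear system of dimension at most $1$.}

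Regard $\theta_i$ as a regular section $\bar\theta_i$ of $R_i\otimes T(-\Theta_0)$, with divisor $\Theta_i$. Regard $v_i$ as a regular section $\bar v_i$ of $R_i(-N_0)$, with divisor $N_i$. After choosing a basis of each line $R_i(c)$, the products
\[
\beta\longmapsto\bar\theta_i(\beta)\,\bar v_i(c-\beta)
\]
are sections of the single line bundle $T(-\Theta_0-N_0^c)$. Their divisors are the $\Phi_i(c)$.

Suppose that $c$ lies in a dense open set over which $V$ is a subbundle. For $\beta\notin\bigcup_iI_{p_i}$, the vector $(\bar\theta_i(\beta)\bar v_i(c-\beta))_i$ lies in the plane $V(c)$, by the definition of $V$. So these $d$ sections span a space of dimension at most $2$. This is a closed condition on $c$, given by the vanishing of $3\times3$ minors. It therefore holds for all $c$.

We will use the following consequence: if two of the $\Phi_i(c)$ are distinct, then every point common to those two lies on all the $\Phi_i(c)$.

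\medskip\noindent
\emph{Step 2. No two of the $\Theta_i$ share a component, no two of the $N_i$ share a component, and all these divisors are nonzero.}

For general $c$, no $\Theta_i$ shares a component with any $N_j^c$. The $\Theta_i$ are pairwise distinct, so the $\Phi_i(c)$ are pairwise distinct. Also no component is common to all the $\Phi_i(c)$. By Step 1, no two of them share a component. This proves the first two claims.

The $\Theta_i$ are effective, distinct and algebraically equivalent, so none is zero. The $N_i$ are effective and algebraically equivalent, because $R_i\in\Pic^0(B)$. So if one of them is zero, all are, and then $R_1\cong\dots\cong R_d$. Suppose this happens.

Let $\pi:\Pic^0_X\to\Pic^0(B)$ be the $k$-homomorphism dual to the inclusion of $B$. Up to sign, it sends $[p_i-p_1]$ to $R_i\otimes R_1^{-1}$, and its restriction to $B$ is the polarization induced from the Jacobian. In particular $\pi|_B$ has finite kernel. We obtain
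\[
\pi(a-d[p_1])=\sum_i\pi([p_i-p_1])=0.
\]
Since $(p_1,a)$ is a $k$-generic point of $I$, it follows that $\pi(a'-d[x])=0$ for all $(x,a')\in I$. So any two points of $I_{p_1}$ differ by an element of $\ker\pi|_B$. This contradicts Lemma~\ref{lem:generic}(iii).

\medskip\noindent
\emph{Step 3. The supports of the $\Theta_i$ are pairwise disjoint cosets of one closed subgroup $C\subset B$.}

Let $i\ne j$, and choose $l\notin\{i,j\}$. By Step 2 we can take
\[
x\in\Supp\Theta_i\setminus\Supp\Theta_l,\qquad y\in\Supp N_j\setminus\Supp N_l.
\]
Put $c=x+y$. Then $x$ lies on $\Phi_i(c)$ and $\Phi_j(c)$, but not on $\Phi_l(c)$. By Step 1,
\[
\Theta_i+N_i^c=\Theta_j+N_j^c.
\]
Since $\Theta_i$ and $\Theta_j$ share no component, $\Theta_i\le N_j^c$. Since $N_i^c$ and $N_j^c$ share no component, $N_j^c\le\Theta_i$. Hence
\begin{equation}\label{eq:coset}
\Supp\Theta_i-x=y-\Supp N_j.
\end{equation}

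Fix $y$. Then \eqref{eq:coset} is a closed condition on $x$ which holds on a dense subset of $\Supp\Theta_i$. So the set $C_i=\Supp\Theta_i-x$ is the same for all $x\in\Supp\Theta_i$. If $h=x'-x\in C_i$, then $C_i-h=\Supp\Theta_i-x'=C_i$. Thus $C_i$ is a closed subgroup.

By \eqref{eq:coset}, $\Supp N_j$ is a coset of $C_i$ for every $j\ne i$. Since $d\ge3$, all the $C_i$ are equal. The cosets $\Supp\Theta_i$ are distinct by Step 2, and hence disjoint.

\medskip\noindent
\emph{Step 4. $\dim A=1$ and $\deg I_{p_1}=2$.}

Regard the divisors as lying on $A$ again. The point $a$ lies on every $I_{p_i}$. By Step 3 it does not lie on every $\Theta_i$, so $a\in\Supp\Theta_0$. Conversely, if $a'\in\Supp\Theta_0\cap A^\circ$, then $D_{a'}$ contains every $p_i$. So $D_{a'}=P$ and $a'=a$. Thus $a$ is an isolated point of the divisor $\Theta_0$. It follows that $\dim A=1$ and that $C$ is finite.

By Lemma~\ref{lem:generic}(ii), $I_{p_1}$ is reduced and all its points are conjugate to $a$ over $k(p_1)$. In particular they lie in $A^\circ$. Therefore $\Theta_0=[a]$, and $I_{p_1}\setminus\{a\}$ is a coset of $C$. By conjugation, deleting \emph{any} one point of $I_{p_1}$ leaves a set all of whose differences are torsion. If $I_{p_1}$ had at least three points, all its differences would be torsion, contradicting Lemma~\ref{lem:generic}(iii). So $\deg I_{p_1}=2$.

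\medskip
Consequently $\iota(x)=I_x$ defines a $k$-morphism $X\to\Sym^2A$, birational onto its image. The divisor $I$ is the pullback of the universal divisor on $\Sym^2A\times A$. Restricting to $X\times\{a'\}$ gives $D_{a'}=\iota^*H_{a'}$ for $a'\in A^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geom}]
Suppose that (a) and (b) fail. Then the assumption made in Section~\ref{sec:families} holds. The line $W_1$ is spanned by $(\theta_1,\dots,\theta_d)$, after a rational trivialization of $T$. By \eqref{eq:mult}, every $W_j$ therefore has full support.

If $W_{j+1}\ne R$, then $W_j$ is admissible by \eqref{eq:mult} and Lemma~\ref{lem:nocoord}. Lemma~\ref{lem:descent} and Proposition~\ref{prop:line} then give $\partial W_j\ge2$. Hence
\[
w_{j+1}\ge\min(d,w_j+2)\quad\text{for all }j\ge1,
\]
and so $w_j\ge\min(d,2j-1)$. By \eqref{eq:genus},
\[
g-1\le\sum_{j\ge1}\max(0,d-2j+1)=\lfloor d^2/4\rfloor.\qedhere
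\]
\end{proof}

\section{Arithmetic consequences}

We use Faltings' theorem \cite{Fa} in the following form. In an abelian variety over a number field $k$, an irreducible closed subvariety whose $k$-points are Zariski dense is a translate, by a $k$-point, of an abelian subvariety defined over $k$.

\begin{proof}[Proof of Theorem~\ref{thm:points}]
If $h^0(P)\ge2$, some nonconstant function in $k(X)$ has polar divisor at most $P$. Since $P$ is a closed point, the polar divisor equals $P$, and (i) holds.

The set $\mathcal S$ of degree $d$ points with $h^0=1$ injects into $\Pic^d_X(k)$. By Faltings' theorem, its Zariski closure is the union of a finite set and finitely many translates $A$ of nonzero abelian subvarieties, with $\mathcal S\cap A$ dense in each $A$.

Fix one such $A$. By semicontinuity, its general member has $h^0=1$. Suppose that the generic divisor were a sum of two nonzero effective divisors over $k(A)$. This decomposition would extend over a dense open subset of $A$, and would decompose some member of $\mathcal S$ over $k$, which is impossible. So $A$ is an abelian family of points.

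Apply Theorem~\ref{thm:geom}. Case (c) is excluded by hypothesis. Each of (a) and (b) describes the points of $\mathcal S\cap A^\circ$, giving (ii) or (iii) respectively. In case (a), the divisor on $Y$ is a closed point because its pullback is one.

It remains to treat the points of $\mathcal S$ in the sets $A\setminus A^\circ$. Their closure has smaller dimension than that of $\mathcal S$, and the same argument applies to them. Induction on this dimension finishes the proof, using finitely many maps in total. The last assertion of the theorem follows from \eqref{eq:DF}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For any nonconstant $k$-morphism $f:X\to Y$, taking preimages of points gives
\begin{equation}\label{eq:pull}
\delta(X/k)\le\delta(Y/k)\deg f.
\end{equation}
Suppose that (3) fails, so that Theorem~\ref{thm:points} applies. If some point is of kind (i), then (1) holds with $Y=\PP^1$. If infinitely many points are of kind (ii), then infinitely many come from a single $f$. So $\delta(Y/k)\le d/\deg f$, and (1) follows from \eqref{eq:pull}.

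Otherwise there is a DF map of degree $d$ with $E(k)$ infinite. Since $g\ge2$, inequality \eqref{eq:DF} gives $1<n<2d$. The sum map gives a morphism $X\to E$ of degree $n$, so $n\ge d$ by \eqref{eq:pull}. If $n=d$ then (1) holds, and if $n>d$ then (2) holds. The last assertion follows from \eqref{eq:DF}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:six}]
Let $d=\bar\delta(X)\in\{6,7\}$, and enlarge $k$ so that $\delta(X/k)=d$. Apply Theorem~\ref{thm:main}. In case (2) there is nothing to prove.

In case (1), applying \eqref{eq:pull} over all finite extensions gives $\bar\delta(Y)=d/\deg f\le3$. By Faltings' theorem and \cite{HS,AH} (see \cite[Theorem 1.2]{KV}), $Y_{\bar k}$ has a map of degree $\bar\delta(Y)$ to $\PP^1$ or to an elliptic curve. Compose it with $f$.

In case (3), we have $g\le10$ if $d=6$, and $g\le13$ if $d=7$. Outside the excluded case, this gives $g\le2d-2$. The gonality of $X_{\bar k}$ is then at most $\lfloor(g+3)/2\rfloor\le d$. It is also at least $\bar\delta(X)=d$, so it equals $d$.
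\end{proof}

\section{Sharpness}

We prove Theorem~\ref{thm:sharp}. The use of Bogomolov instability to exclude maps of low degree follows Reider and Lazarsfeld; compare \cite{SV}. We work over $\bar\Q$ until the last step.

\subsection{The curve}

Let $E_1$ be an elliptic curve, and let $E_2$ be the elliptic curve with an automorphism $\omega$ of order $3$. Let $\Delta=(\Z/3)^2$ act on $E_1$ by translation by $E_1[3]$. Let it act on $E_2$ through $\omega$ and translation by a nonzero fixed point of $\omega$. The quotient $S=(E_1\times E_2)/\Delta$ is a bielliptic surface, so $K_S\equiv0$ and $\chi(\cO_S)=0$.

Let $F$ be a fibre of the Albanese map $\alpha:S\to E:=E_1/\Delta$. Let $F'$ be a general fibre of $S\to E_2/\Delta\cong\PP^1$. Then $F\cdot F'=9$, and $\alpha|_{F'}$ is \'etale of degree $9$. By Serrano \cite[Theorem 1.4]{Se}, the classes $F'/3$ and $F/3$ form a basis of $\operatorname{Num}(S)$. Write $(x,y)$ for $xF'/3+yF/3$, so that
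\[
(x,y)\cdot(x',y')=xy'+x'y,\qquad(x,y)\cdot F=3x,\qquad(x,y)\cdot F'=3y.
\]
Effective classes have $x,y\ge0$. A line bundle with $x,y>0$ is ample, and has $h^0=xy$ by Kodaira vanishing.

Put $r=\lceil d/2\rceil$ and $s=\lfloor d/2\rfloor\ge5$, and let $L$ be a line bundle of class $(r,s)$. We have $L^2\ge10$, and $L$ has degree at least $5$ on every curve. So $L$ is very ample by Reider's theorem \cite[Chapter 9]{Fr}. A smooth $X\in|L|$ has genus
\[
g=rs+1=\lfloor d^2/4\rfloor+1.
\]
By the Lefschetz theorem, $\alpha^*:\Pic^0E\to\Pic^0X$ is injective. Let $J'$ be its cokernel.

In a Lefschetz pencil in $|L|$, the $\ell$-adic monodromy on the vanishing cohomology is open in the symplectic group \cite[Th\'eor\`eme 5.10]{De}. So $J'$ has endomorphism ring $\Z$ for the geometric generic member. An abelian scheme over a variety over $\bar\Q$ has a closed fibre with the same endomorphism ring as its geometric generic fibre \cite[Corollary 1.5]{No}. We may therefore fix a smooth $X\in|L|$ over $\bar\Q$ for which $J'$ is simple.

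\begin{lemma}\label{lem:covers}
Every morphism $f:X\to Y$ of degree at least $2$, with $g(Y)\ge1$, factors through $\alpha|_X$. In particular its degree is a multiple of $3r$, and so exceeds $d$.
\end{lemma}

\begin{proof}
By Riemann--Hurwitz, $g(Y)\le(g+1)/2<g-1=\dim J'$. So $f^*\Pic^0Y$ maps to zero in $J'$. Hence $Y$ has genus one, and $f^*$ factors through the injection $\alpha^*$. Dualizing gives the claim.
\end{proof}

\begin{lemma}\label{lem:bog}
If $e\le d$, then $X$ has no nonconstant morphism of degree $e$ to $\PP^1$ and no DF map of degree $e$.
\end{lemma}

\begin{proof}
We first put the two cases in the same form. Suppose that $X\to\Sym^2E'$ is a DF map of degree $e$. By \eqref{eq:DF}, the induced map $X\to E'$ has degree $n$ with $1<n<2e\le4r$. By Lemma~\ref{lem:covers} we may identify it with $\alpha|_X$. The ruled surface $\Sym^2E'\to E'$ is the projective bundle of a stable bundle $\cF$ of rank $2$ and degree $\varepsilon=1$, with $\cO(1)\equiv H$. For a morphism to $\PP^1$, take instead $\cF=\cO_E^2$ and $\varepsilon=0$. In both cases the map is given by a surjection $\alpha^*\cF|_X\to N$ onto a line bundle of degree $e$ on $X$.

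Let $\cG$ be the kernel of $\alpha^*\cF\to N$ on $S$. It is locally free of rank $2$, with $c_1\equiv\varepsilon F-L$ and $c_2=e-3r\varepsilon$ \cite[Chapter 2]{Fr}. Since $r,s\ge5$ and $e\le r+s$,
\[
c_1^2-4c_2=2rs+6r\varepsilon-4e>0.
\]
By Bogomolov's theorem \cite[Chapter 9]{Fr}, there is an inclusion $\cO_S(-D)\subset\cG$ such that the class $\xi=-2D-c_1$ is positive on ample classes and satisfies $\xi^2\ge c_1^2-4c_2$. Write $D+\varepsilon F/2\equiv(x,y)$. Then $x$ is an integer, and so is $y$ if $\varepsilon=0$. Since $\xi=(r-2x,s-2y)$, we get
\begin{equation}\label{eq:bog}
x<r/2,\qquad y<s/2,\qquad sx+ry-2xy\le d-3r\varepsilon/2.
\end{equation}

Restrict $\cO_S(-D)\to\alpha^*\cF$ to general fibres $F$ and $F'$. The target is trivial on $F$. It is semistable of slope $9\varepsilon/2$ on $F'$. Hence $x\ge0$ and $y\ge0$.

If $x=0$, the image of $\cO_F(-D)$ in $\cO_F^2$ is a constant line. This line is the kernel of the surjection onto $N$ at each of the $3r$ points of $X\cap F$. So these points all have the same image under the given map. That is impossible both for a birational map and for a map of degree $e<3r$. Thus $x\ge1$.

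If $\varepsilon=1$, then
\[
sx+y(r-2x)\ge s>d-3r/2,
\]
contradicting \eqref{eq:bog}.

Now let $\varepsilon=0$. The argument that excluded $x=0$ applies also to $F'$, since $3s>d$. So $y\ge1$. If $(x,y)=(1,1)$, then $h^0(D)=1$, and the two components of $\cO_S(-D)\to\cO_S^2$ are proportional. Their common zero divisor has class $(1,1)$, so it does not contain $X$. The map $X\to\PP^1$ is then constant, a contradiction.

In the remaining cases $x,y\ge1$ and $x+y\ge3$. The function $sx+ry-2xy$ increases in each variable on the region $x<r/2$, $y<s/2$. Comparing with its values at $(2,1)$ and $(1,2)$ gives
\[
sx+ry-2xy\ge\min(2s+r-4,\ s+2r-4)=d+s-4>d.
\]
This again contradicts \eqref{eq:bog}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sharp}}

Let $\Gamma$ be a line bundle of class $(1,1)$. Choose a number field $k$ over which $S$, $\alpha$, $X$ and $\Gamma$ are defined and $E$ has positive rank. For each $\eta\in\Pic^0(E)(k)$, the system $|\Gamma\otimes\alpha^*\eta|$ has exactly one member. It cuts out an effective $k$-rational divisor of degree $r+s=d$ on $X$. Distinct $\eta$ give distinct divisor classes on $X$.

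Hence $e=\delta(X/k')\le d$ for every finite extension $k'/k$, and $e\ge2$ by Faltings' theorem. Lemmas~\ref{lem:covers} and~\ref{lem:bog} exclude cases (1) and (2) of Theorem~\ref{thm:main} for $X/k'$. So case (3) holds, which gives $\lfloor d^2/4\rfloor\le\lfloor e^2/4\rfloor$. Therefore $e=d$. \qed

\medskip
These curves have infinitely many points of degree $d$, none of which is of kind (i), (ii) or (iii). So the genus hypothesis of Theorem~\ref{thm:points} is also sharp for every $d\ge10$.

\end{document}
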